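# The Gottschalk conjecture for Lipschitz vector fields

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that every Lipschitz vector field on the three-sphere has an orbit that is not dense. In particular there is no smooth minimal flow on $S^3$, which settles the Gottschalk conjecture in the form posed by Smale. More generally, a closed three-manifold that carries a minimal Lipschitz vector field is aspherical. No invariant volume or symplectic structure is assumed. The proof uses embedded minimal spheres for metrics that are stretched transversally to the flow.

## 1. Introduction

A flow, or the vector field generating it, is *minimal* if every orbit is dense. Gottschalk [G] asked in 1958 whether $S^3$ carries a minimal flow. The expected negative answer is known as the Gottschalk conjecture. Smale [Sm] posed the question for $C^\infty$ vector fields among the additional problems in his list for the 21st century.

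### Previous results

The conjecture cannot be proved by finding periodic orbits, because K. Kuperberg [K] constructed smooth flows on $S^3$ with no fixed points and no periodic orbits. Its analogue for diffeomorphisms is false, by Fathi and Herman [FaH].

The positive results concern special classes of volume-preserving flows.

- Reeb flows on $S^3$ have periodic orbits, by Hofer [H]. Taubes [T1] extended this to all closed three-manifolds. Hutchings and Taubes [HT] extended it to stable Hamiltonian flows on manifolds other than torus bundles.
- Taubes [T2] showed that exact volume-preserving flows with nonzero helicity are not uniquely ergodic.
- Fish and Hofer [FH] proved that the Hamiltonian flow on a smooth compact regular energy level in $\mathbb R^4$ is never minimal. They proved the same for negative ends of certain exact symplectic cobordisms.
- Prasad [P] showed that on such a level in $\mathbb R^4$ the proper compact invariant sets have dense union. Cristofaro-Gardiner and Prasad [CP] proved related results for Reeb flows and surface maps.

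To our knowledge the conjecture was open even for $C^\infty$ volume-preserving flows.

### New results

**Theorem 1.** *No Lipschitz vector field on $S^3$ is minimal.*

**Theorem 2.** *If a closed smooth three-manifold carries a minimal Lipschitz vector field, then its universal cover is contractible.*

Many aspherical three-manifolds do carry minimal flows. Irrational flows on $T^3$ and horocycle flows are examples. Flows that are merely continuous are not treated here. Theorem 2 also says nothing about aspherical energy levels in $\mathbb R^4$, which are covered by [FH].

Theorem 1 follows from the next two results.

**Theorem 3.** *For every $L\ge 1$ there is $r_0>0$ with the following property. Let $V$ be a smooth vector field on the round $S^3$ with $|V|\ge 1/L$ and $\|V\|_{C^1}\le L$. If $V$ preserves some smooth volume form, then some orbit of $V$ misses a ball of radius $r_0$.*

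It is essential that $r_0$ does not depend on the volume form.

**Theorem 4.** *Let $X$ be a minimal Lipschitz vector field on a closed oriented three-manifold. Then $X$ is a uniform limit of smooth vector fields $V_n$ such that $\sup_n\|V_n\|_{C^1}<\infty$ and each $V_n$ preserves a smooth volume form.*

### Results used

Besides standard elliptic theory we use two existence theorems.

**Simon–Smith** [S]; see [CD, DP]. Every smooth Riemannian metric on $S^3$ admits a smooth embedded minimal two-sphere.

**Meeks–Yau** [MY]. Let $M$ be a closed oriented Riemannian three-manifold with $\pi_2(M)\neq0$. There is a minimal immersion $S^2\to M$ that has least area among homotopically nontrivial maps. It is either an embedding or a double cover of an embedded projective plane.

The second of these, and the Poincaré conjecture (Perelman; see [MT]), are needed only for Theorem 2.

### Outline

Given a volume-preserving field $V$, we stretch the metric transversally to $V$ and take an embedded minimal sphere. We show that it contains a disc of definite size transverse to $V$ (Section 3). The rest of the sphere cannot cross this disc. If every orbit met the disc, the whole sphere would be nearly transverse to $V$, and this contradicts Stokes' theorem (Section 4). Theorem 4 is proved by solving a stationary fast-diffusion equation (Section 5).

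The idea of playing a transverse piece of surface of definite size against dense orbits comes from the intersection argument of Fish and Hofer [FH]. The link between volume-preserving flows and transverse minimal surfaces goes back to Sullivan [Su]. The normalization in Section 3 is in the spirit of Brody's lemma [B].

## 2. Minimal spheres in a stretched metric

In Sections 2–4, $M\subset\mathbb R^m$ is a closed connected oriented three-manifold with induced metric $g$. Fix a smooth nowhere vanishing one-form $\lambda$ and a number $L$. Call a smooth vector field $V$ *admissible* if
$$\lambda(V)=1,\qquad \|V\|_{C^1}\le L,$$
and $V$ preserves a smooth positive volume form $\Omega$. Its flow is denoted $\phi^t$.

A constant is *uniform* if it depends only on $M,\lambda,L$. The letters $C,c$ denote positive uniform constants, and $O(\cdot)$ is uniform as well.

Let $e_1,e_2$ be a local $g$-orthonormal frame of $\xi=\ker\lambda$ such that $(e_1,e_2,V)$ is positively oriented. We take it from a fixed finite family of frames with bounded derivatives. Let $(e^1,e^2,\lambda)$ be the dual coframe. The brackets of $e_1,e_2,V$ have uniformly bounded coefficients in this frame.

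The volume form $e^1\wedge e^2\wedge\lambda$ is globally defined and independent of $V$. Write
$$\Omega=\rho\,e^1\wedge e^2\wedge\lambda,\qquad \omega=\iota_V\Omega=\rho\,e^1\wedge e^2 .$$
Since $V$ preserves $\Omega$, we have $d\omega=0$ and $V\log\rho=O(1)$.

For $\tau>0$ put
$$\varepsilon=\tau\rho^{-1/2},\qquad G=\varepsilon^{-2}\big((e^1)^2+(e^2)^2\big)+\lambda^2 .$$
We always take $\tau$ so small that $\varepsilon\le\frac12$ and $|d\varepsilon|_g\le1$. The metric $G$ has the orthonormal frame
$$E_1=\varepsilon e_1,\qquad E_2=\varepsilon e_2,\qquad E_3=V,$$
with dual coframe $E^a$. Its volume form is $\tau^{-2}\Omega$, so $\operatorname{div}_GV=0$.

Write $\varepsilon_i=e_i(\varepsilon)$. Since $V\log\varepsilon=O(1)$,
$$
\begin{aligned}
[E_1,E_2]&=\varepsilon_1E_2-\varepsilon_2E_1+O(\varepsilon),\\
[V,E_i]&=O(1)E_1+O(1)E_2+O(\varepsilon)V\qquad(i=1,2).
\end{aligned}\tag{2.1}
$$
The error in the first line is measured in the metric $G$.

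A *$\tau$-sphere* is a minimal immersion $f:S\to(M,G)$ of an oriented two-sphere $S$ whose image is an embedded surface. We give $S$ the metric $f^*G$, its complex structure, and its area form $dA$. The total area is $|S|$. Let $N=\sum\nu_aE_a$ be the positive unit normal, and put
$$w=\nu_3,\qquad u=\sqrt{1-w^2}=|f^*\lambda|,\qquad \Pi_{ab}=\delta_{ab}-\nu_a\nu_b .$$
Then
$$f^*\omega=\tau^2w\,dA.\tag{2.2}$$

Let $|df|$ be the Hilbert–Schmidt norm of $df$ as a map from $(S,f^*G)$ to $(M,g)$. Note that the target carries the *unstretched* metric. Since $|f^*e^1|^2+|f^*e^2|^2=\varepsilon^2(2-u^2)$,
$$c(u^2+\varepsilon^2)\le|df|^2\le C(u^2+\varepsilon^2).\tag{2.3}$$

**Lemma 2.1.** *For every $\tau$-sphere and every smooth one-form $\sigma$ on $M$,*
$$|d(f^*\sigma)|+|d(*f^*\sigma)|\le C\|\sigma\|_{C^1}|df|^2 .$$

*Proof.* The bound for $d(f^*\sigma)=f^*d\sigma$ is immediate.

For a vector field $Y$, let $\operatorname{div}_SY$ be the trace of $\nabla^GY$ over the tangent plane of $S$. Since $f$ is minimal, $d(*f^*\sigma)=\operatorname{div}_S(\sigma^\sharp)\,dA$, where
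$$\sigma^\sharp=\sigma(e_1)\,\varepsilon E_1+\sigma(e_2)\,\varepsilon E_2+\sigma(V)\,V$$
is the $G$-dual of $\sigma$. The tangential parts of $\varepsilon E_1,\varepsilon E_2,V$ have length $O(|df|)$. Hence the terms in which a coefficient $\sigma(e_i)$ or $\sigma(V)$ is differentiated are $O(\|\sigma\|_{C^1}|df|^2)$. It remains to bound $\operatorname{div}_SV$ and $\operatorname{div}_S(\varepsilon E_i)$.

Because $\Pi$ is symmetric and the frame is orthonormal,
$$\operatorname{div}_SE_j=\sum_{a,b}\Pi_{ab}\,G([E_a,E_j],E_b).$$
For $j=3$, the part coming from $\delta_{ab}$ is $\operatorname{div}_GV=0$. Since $|\nu_1|,|\nu_2|\le u$, (2.1) gives
$$\operatorname{div}_SV=O(u^2+\varepsilon u).\tag{2.4}$$
For $j=1$, we use $|\Pi_{3b}|\le u$ and obtain
$$\operatorname{div}_SE_1=-\varepsilon_1\Pi_{22}+\varepsilon_2\Pi_{12}+O(u+\varepsilon).\tag{2.5}$$
The derivative of $\varepsilon$ along the tangential part of $E_1$ is $\varepsilon\varepsilon_1\Pi_{11}+\varepsilon\varepsilon_2\Pi_{12}+O(\varepsilon u)$. Therefore
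$$\operatorname{div}_S(\varepsilon E_1)=\varepsilon\varepsilon_1(\Pi_{11}-\Pi_{22})+2\varepsilon\varepsilon_2\Pi_{12}+O(\varepsilon u+\varepsilon^2).$$
Both $|\Pi_{11}-\Pi_{22}|$ and $|\Pi_{12}|$ are at most $u^2$, so this is $O(u^2+\varepsilon^2)$. The same holds for $\varepsilon E_2$. Now apply (2.3). ∎

## 3. A transverse disc of definite size

**Proposition 3.1.** *There is a uniform $r_0>0$ with the following property. Let $V$ be admissible, and let $\tau$-spheres $f$ be given for a sequence $\tau\to0$. After passing to a subsequence, there is a flow box*
$$Q=\{(y,t):y\in\mathbb R^2,\ |y|<R,\ |t|<H\}\subset M,\qquad V=\partial_t,\qquad H<\tfrac12,$$
*independent of $\tau$, such that:*

1. *$Q$ contains a $g$-ball of radius $r_0$, and its coordinates extend to a neighbourhood of $\overline Q$;*
2. *each $f(S)$ contains a graph $D=\{(y,h(y)):|y|<R\}$, where $h=h_\tau$ is smooth, $|h|\le H/2$ and $|dh|\le C$.*

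*Proof.* **Step 1: a vector field on the sphere.** Let $\theta$ be the $(1,0)$-part of $f^*\lambda$. In a holomorphic coordinate $\zeta$ write $\theta=\vartheta\,d\zeta$, and regard $f$ as a map to $\mathbb R^m$. Apply Lemma 2.1 to $\lambda$ and to the differentials of the coordinate functions of $\mathbb R^m$. This gives
$$|\vartheta_{\bar\zeta}|+|f_{\zeta\bar\zeta}|\le C|f_\zeta|^2.\tag{3.1}$$
We have $|\vartheta|\le C|f_\zeta|$ everywhere. By (2.3),
$$|\vartheta|\ge c|f_\zeta|\quad\text{on }\{u\ge\varepsilon/2\}.\tag{3.2}$$

Choose a smooth function $\chi:S\to[0,1]$ that equals $1$ on $\{u\ge\varepsilon\}$ and is supported in $\{u>\varepsilon/2\}$. Define a smooth $(0,1)$-form on $S$ by
$$a=\chi\,\frac{\vartheta_{\bar\zeta}}{\vartheta}\,d\bar\zeta .$$
This expression does not depend on $\zeta$. By (3.1) and (3.2), $|a(\partial_{\bar\zeta})|\le C|f_\zeta|$.

Since $S$ is a sphere, there is a smooth complex function $v$ with $\bar\partial v=a$, and there is a holomorphic vector field $Z_0\not\equiv0$. Put
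$$Z=e^{-v}Z_0,\qquad W=df(Z):S\to\mathbb C^m,$$
and scale $Z_0$ so that $\max|W|=1$. Writing $Z=z\,\partial_\zeta$, we compute
$$\bar ZW=|z|^2f_{\zeta\bar\zeta}-a(\bar Z)W,\qquad [\bar Z,Z]=-a(\bar Z)Z+\overline{a(\bar Z)}\,\bar Z .$$
Here $|a(\bar Z)|\le C|W|\le C$.

Write $Z=Y_1-iY_2$ with $Y_1,Y_2$ real. These two fields are orthogonal and have the same length. The formulas above give
$$|(Y_1+iY_2)W|\le C,\qquad [Y_1,Y_2]=b_1Y_1+b_2Y_2,\quad |b_1|,|b_2|\le C.\tag{3.3}$$

**Step 2: a good point.** We claim that there is $x_0\in S$ with
$$u(x_0)\le\varepsilon(x_0),\qquad |W(x_0)|\ge c.\tag{3.4}$$
Choose $x_1$ with $|W(x_1)|=1$. If $u\le\varepsilon$ at $x_1$, take $x_0=x_1$.

Otherwise $x_1$ lies in the open set $\mathcal O=\{u>\varepsilon\}$, and $|\theta(Z)|\ge c$ at $x_1$ by (3.2). The one-form $f^*\lambda$ has a zero on the sphere, so $\mathcal O\neq S$. By the choice of $a$, the function $\theta(Z)$ is holomorphic on $\mathcal O$. The maximum principle gives $x_0\in\partial\mathcal O$ with $|\theta(Z)(x_0)|\ge c$. Since $|\theta(Z)|\le C|W|$, this proves (3.4).

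**Step 3: a chart with uniform estimates.** Use the flows of $Y_1$ and $Y_2$ to define
$$F:\mathbb R^2\to S,\qquad F(s_1,s_2)=\exp(s_1Y_1)\exp(s_2Y_2)(x_0).$$
The image of $F$ avoids the zeros of $Z$, since these are fixed by both flows. We have $\partial_1F=Y_1$. Write $\partial_2F=m_1Y_1+m_2Y_2$. Then $(m_1,m_2)=(0,1)$ when $s_1=0$. The vector $\partial_2F$ is transported by the flow of $Y_1$, so $\partial_1m_i=-b_im_2$. Thus
$$|m_1|+|m_2-1|\le C|s_1|\qquad(|s_1|\le1).\tag{3.5}$$

Put $U=W\circ F$. By (3.3) and (3.5), on a disc of uniform radius about $0$,
$$|U|\le1,\qquad |(\partial_1+i\partial_2)U|\le C+C|s|\,|dU| .$$
Let $\eta$ be a cutoff function equal to $1$ on $\{|s|\le\delta\}$ and supported in $\{|s|<2\delta\}$. The Calderón–Zygmund inequality gives
$$\|d(\eta U)\|_{L^4}\le C\|(\partial_1+i\partial_2)(\eta U)\|_{L^4}\le C\delta\|d(\eta U)\|_{L^4}+C_\delta ,$$
where $C_\delta$ depends only on $\delta$ and uniform constants. Fix a uniform $\delta$ so small that the first term on the right can be absorbed. By Morrey's inequality, $U$ has uniformly bounded $C^{1/2}$ norm on $\{|s|\le\delta\}$.

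The map $\Gamma=f\circ F$ satisfies $\partial_1\Gamma=\operatorname{Re}U$ and $\partial_2\Gamma=m_1\operatorname{Re}U-m_2\operatorname{Im}U$. Hence, for $|s|\le\delta$,
$$|d\Gamma(s)|\le C,\qquad |d\Gamma(s)-d\Gamma(0)|\le C|s|^{1/2}.\tag{3.6}$$

Let $\ell$ be the length of $Y_1(x_0)$. At $x_0$, (2.3) and (3.4) give $c\le|W|=\ell|df|\le C\ell\varepsilon$. Also $w^2\ge1-\varepsilon^2\ge\frac34$ there. Therefore
$$|e^1\wedge e^2(\partial_1\Gamma,\partial_2\Gamma)|=\varepsilon^2\ell^2|w|\ge c\quad\text{at }s=0.\tag{3.7}$$

**Step 4: the graph.** Pass to a subsequence along which $\Gamma(0)$ converges to a point $p$. Consider
$$\Psi(y,t)=\phi^t(\exp^g_py),\qquad y\in\xi_p\cong\mathbb R^2.$$
Since $\|V\|_{C^1}\le L$, near the origin we have $|d\Psi(y,t)-d\Psi(0,0)|\le C(|y|+|t|)$. So $\Psi$ is a uniformly bi-Lipschitz chart on a neighbourhood of the origin of uniform size. In this chart $V=\partial_t$, and $dy=(e^1,e^2)$ at $p$.

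By (3.6) and (3.7), for small $\tau$ the differential of $y\circ\Gamma$ at $0$ has uniformly bounded inverse. Its differential at $s$ differs from this by at most $C|s|^{1/2}+o(1)$, where $o(1)\to0$ as $\tau\to0$. By the inverse function theorem, $y\circ\Gamma$ is a uniformly bi-Lipschitz diffeomorphism on a disc of uniform radius. For small $\tau$ its image contains $\{|y|<R\}$, with $R$ uniform.

Thus $f(S)$ contains the graph of a smooth function $h$ on $\{|y|<R\}$. We have $|dh|\le C_1$ with $C_1\ge1$ uniform, and $h(0)\to0$. Decrease $R$ so that $H=4C_1R$ is less than $\frac12$ and the closed box lies in the chart. Then $|h|\le H/2$ for small $\tau$, and the box contains a ball of uniform radius about $p$. ∎

## 4. Some orbit misses the box

Keep the notation of Proposition 3.1. In this section we assume:
$$\textit{every orbit of $V$ meets $Q$.}\tag{$*$}$$
The letter $K$ denotes constants that may depend on $V$, $\Omega$, $Q$ and other fixed data, but not on $\tau$. In particular $\varepsilon\le K\tau$.

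If a fixed bounded one-form $\sigma$ annihilates $V$, then $\sigma=\varepsilon\big(\sigma(e_1)E^1+\sigma(e_2)E^2\big)$. Hence
$$|f^*\sigma|\le K\tau.\tag{4.1}$$

We now use embeddedness. The graph $D$ is closed in $Q$ and open in the embedded surface $f(S)$. So $f^{-1}(Q)$ is the disjoint union of the two *open* sets
$$S^-=f^{-1}\{t\le h(y)\},\qquad S^+=f^{-1}\{t>h(y)\}.$$

Let $\kappa$ be a smooth function, or a smooth one-form annihilating $V$, with compact support in $Q$. Integrate its coefficients in $t$ to define
$$I^-\kappa=\int_{-H}^t\kappa\,dt',\qquad I^+\kappa=-\int_t^H\kappa\,dt'$$
on $Q$. Define $I\kappa$ on $S$ to be $f^*I^\pm\kappa$ on $S^\pm$ and zero elsewhere.

The sets $\operatorname{supp}(I^-\kappa)\cap\{t\le H/2\}$ and $\operatorname{supp}(I^+\kappa)\cap\{t\ge-H/2\}$ are compact in $Q$, and $|h|\le H/2$. Therefore $I\kappa$ is smooth on $S$ and has compact support in $f^{-1}(Q)$.

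**Lemma 4.1.** *For each fixed smooth one-form $\beta$ on $M$ there is a smooth function $\psi$ on $S$ with*
$$|\psi|\le K,\qquad |f^*\beta-d\psi|\le K\tau .$$

*Proof.* By $(*)$, finitely many sets $\phi^{t_j}(Q)$ cover $M$. Write $\beta(V)=\sum k_j$, with $k_j$ smooth and compactly supported in $\phi^{t_j}(Q)$. Put
$$\psi_0=-\sum_j\int_0^{t_j}k_j\circ\phi^t\,dt .$$
Then
$$\kappa:=\beta(V)-V\psi_0=\sum_jk_j\circ\phi^{t_j}$$
has compact support in $Q$. Set $\psi=\psi_0\circ f+I\kappa$.

On $S^\pm$, the form $f^*\beta-d\psi$ is the pullback of $\beta-d\psi_0-dI^\pm\kappa$. Near any other point of $S$ it is the pullback of $\beta-d\psi_0$, and $\kappa$ vanishes near the image of that point. In each case we are pulling back a fixed bounded form that annihilates $V$. Apply (4.1). ∎

**Lemma 4.2.** $\displaystyle\int_Su^2\,dA\le K\tau^2|S|$.

*Proof.* Let $\psi$ be given by Lemma 4.1 for $\beta=\lambda$. For $A>0$, Stokes' theorem, Lemma 2.1 and (2.3) give
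$$0=\int_Sd\big(e^{A\psi}*f^*\lambda\big)\ge\int_Se^{A\psi}\big(Au^2-AK_1\tau u-K_1(u^2+\tau^2)\big)\,dA ,$$
with $K_1$ independent of $A$ and $\tau$. Use $K_1\tau u\le\frac12u^2+\frac12K_1^2\tau^2$ and take $A=2K_1+2$. This gives $\int e^{A\psi}u^2\,dA\le K\tau^2\int e^{A\psi}\,dA$. Since $|\psi|\le K$, the lemma follows. ∎

Thus $w$ is close to $\pm1$ on most of $S$. The next lemma controls its changes of sign.

**Lemma 4.3.** $\displaystyle\int_S|dw|\,dA\le K\tau^2|S|$.

*Proof.* Fix a metric connection on $(\xi,g)$, with connection form $\varpi$ in the frame $e_1,e_2$. Define a $G$-metric connection on $TM$ by
$$\nabla'E_1=\varpi\otimes E_2,\qquad \nabla'E_2=-\varpi\otimes E_1,\qquad \nabla'V=0 .$$
It is globally defined, because the $E_i$ have the same transition functions as the $e_i$. Let $P$ be the endomorphism $T\mapsto\nabla'_TN$ of $TS$. Since $\nabla'V=0$,
$$|dw|\le u|P| .\tag{4.2}$$
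In an orthonormal frame of $TS$,
$$|P|^2=(\operatorname{tr}P)^2+(P_{12}-P_{21})^2-2\det P.\tag{4.3}$$
We estimate the three terms. Locally $P=P^0+O(u)$, where $P^0(T)=\sum d\nu_a(T)E_a$.

*The trace.* Minimality says $\operatorname{div}_SN=0$, so $\operatorname{tr}P^0=-\sum\nu_a\operatorname{div}_SE_a$. This is $O(u)$, by (2.4), (2.5) and the analogue of (2.5) for $E_2$.

*The skew part.* Differentiating the identity $\sum\nu_af^*E^a=0$ gives
$$\sum d\nu_a\wedge f^*E^a=-\sum\nu_af^*dE^a .$$
The left side is $\pm(P^0_{12}-P^0_{21})\,dA$. By (2.1), $|dE^1|_G$ and $|dE^2|_G$ are $O(1)$, and $|dE^3|_G=O(\varepsilon)$. So the skew part is $O(u+\varepsilon)$.

*The determinant.* Project $\nabla'$ to a metric connection on $TS$. By the Gauss equation, its curvature is $\det P$ plus a term of absolute value at most $|f^*d\varpi|\le C|df|^2$. By Chern–Gauss–Bonnet, this curvature has integral $4\pi>0$. Hence
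$$-\int_S\det P\,dA\le C\int_S|df|^2\,dA .$$

Integrating (4.3) and using (2.3) and Lemma 4.2, we get $\int_S|P|^2\,dA\le K\tau^2|S|$. The lemma now follows from (4.2), Lemma 4.2 and Cauchy–Schwarz. ∎

By Stokes' theorem and Lemma 4.3, smooth one-forms $\gamma$ on $S$ with $|\gamma|\le K\tau$ satisfy
$$\Big|\int_Sw\,d\gamma\Big|=\Big|\int_Sdw\wedge\gamma\Big|\le K\tau^3|S|.\tag{4.4}$$

**Proof of Theorem 3.** Let $M=S^3$. First suppose that $V$ is admissible. The Simon–Smith theorem provides a $\tau$-sphere for every small $\tau$. Let $Q$ be given by Proposition 3.1, and suppose that $(*)$ holds.

Since $H^2(S^3;\mathbb R)=0$, we can write $\omega=d\beta$. Take $\psi$ from Lemma 4.1 and put $\gamma=f^*\beta-d\psi$. Then $d\gamma=f^*\omega$. By Lemma 4.2, (2.2) and (4.4),
$$\tau^2(1-K\tau^2)|S|\le\tau^2\int_Sw^2\,dA=\int_Sw\,d\gamma\le K\tau^3|S| .$$
This is false for small $\tau$. So some orbit misses $Q$, and hence misses a ball of uniform radius.

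Now consider all the fields in the statement of the theorem. They form a precompact set in $C^0$, whose closure consists of nowhere vanishing fields. So there are finitely many smooth one-forms such that each of these fields satisfies $\lambda(V)\ge1$ for one of the forms $\lambda$.

The field $V/\lambda(V)$ has the same orbits as $V$. If $V$ preserves $\Omega$, then $V/\lambda(V)$ preserves $\lambda(V)\Omega$. Its $C^1$ norm is bounded in terms of $L$. Apply the admissible case to each of the finitely many forms. ∎

## 5. Approximation by volume-preserving fields

We prove Theorem 4. Fix a Riemannian metric on $M$. In this section $C$ and $c$ depend only on the metric and on $X$, and the notation is independent of Sections 2–4.

Mollify $X$ at scale $s$ in finitely many charts, using a partition of unity. Multiply the result by a cutoff function of $s$ that equals $1$ near $0$ and vanishes beyond a small fixed value. We obtain vector fields $X_s$, smooth in $(x,s)\in M\times(0,\infty)$, with
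$$|X_s|\le C,\qquad |X_s-X|\le Cs,\qquad |\nabla^j\partial_s^lX_s|\le Cs^{1-j-l}\quad(1\le j+l\le3).\tag{5.1}$$

Choose $\Lambda\ge0$ with $\operatorname{Ric}\ge-\Lambda$. Let $d$ be the diameter of $M$, and put $k=8+2\Lambda d^2$. We look for a smooth function $r:M\to(0,\infty)$ such that
$$V(x)=X_{r(x)}(x)+r\nabla r$$
preserves $r^{-k}\,d\mathrm{vol}$. This condition reads $r\operatorname{div}V=k\,V(r)$, that is,
$$r^2\Delta r=(k-1)r|\nabla r|^2+B(x,r)\cdot\nabla r+b(x,r),\tag{5.2}$$
where
$$B(x,s)=kX_s-s\,\partial_sX_s,\qquad b(x,s)=-s\operatorname{div}X_s .$$
By (5.1), $|B|\le C$ and $|b|\le Cs$. The first derivatives of $B$ and $b$ in $(x,s)$ are bounded by $C$, and their second derivatives by $C/s$.

**Lemma 5.1.** *Every smooth positive solution of (5.2) with $\min r\le1$ satisfies*
$$|\nabla r|\le C,\qquad r|\nabla^2r|\le C .$$
*The same bounds hold if $X_s$ is replaced by $\mu X_s$ with $\mu\in[0,1]$.*

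*Proof.* We use Bernstein's method. Only the stated bounds on $B$ and $b$ enter, so the last assertion will be automatic. From now on $B$ and $b$ denote their compositions with $x\mapsto(x,r(x))$. Put
$$q=|\nabla r|^2,\qquad \mathsf H=\nabla^2r,\qquad z=r^2|\mathsf H|^2,$$
$$\mathcal L=r^2\Delta-\big(2(k-1)r\nabla r+B\big)\cdot\nabla .$$

*First derivatives.* Differentiate (5.2) along $\nabla r$ and use Bochner's formula. Since $|\nabla B|+|\nabla b|\le C(1+\sqrt q)$,
$$\tfrac12\mathcal Lq\ge z-\Lambda r^2q-2qr\Delta r+(k-1)q^2-C(1+q)^{3/2}.$$
Now $2qr|\Delta r|\le2q\sqrt{3z}\le\frac12z+6q^2$. Hence
$$\tfrac12\mathcal Lq\ge\tfrac12z+(k-7)q^2-\Lambda r^2q-C(1+q)^{3/2}.\tag{5.3}$$
At a maximum point of $q$ we have $\mathcal Lq\le0$ and $r^2\le(1+d\sqrt q)^2\le2+2d^2q$. By the choice of $k$, it follows that $q^2\le C(1+q)^{3/2}$ there. So $q\le C$ and $r\le C$ on $M$. Then (5.3) gives
$$\mathcal Lq\ge z-C.\tag{5.4}$$

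*Second derivatives.* Differentiate (5.2) twice and commute covariant derivatives. Apart from $\mathcal L\mathsf H$, the terms that appear are contractions of
$$r\nabla r\otimes\nabla\mathsf H,\quad \nabla r\otimes\nabla r\otimes\mathsf H,\quad r\,\mathsf H\otimes\mathsf H,\quad \nabla B\otimes\mathsf H,\quad \nabla^2B\otimes\nabla r,\quad \nabla^2b,$$
and curvature terms bounded by $C(1+|\mathsf H|)$. We have $|\nabla B|\le C$ and $|\nabla^2B|+|\nabla^2b|\le C(r^{-1}+|\mathsf H|)$. Therefore
$$|\mathcal L\mathsf H|\le C\big(r|\nabla\mathsf H|+r|\mathsf H|^2+|\mathsf H|+r^{-1}\big).$$
Equation (5.2) gives $\mathcal Lr=b-(k-1)rq$, so $|\mathcal L(r^2)|\le Cr^2$. With $J=r^2|\nabla\mathsf H|$, the product rule now gives
$$\mathcal Lz\ge2J^2-C\sqrt z\,(J+z+\sqrt z+1)\ge J^2-C(1+z)^{3/2}.\tag{5.5}$$
Also $r|\nabla q|\le C\sqrt z$ and $r|\nabla z|\le Cz+2\sqrt z\,J$.

As in Shi's derivative estimates [Sh], consider $(A+q)z$ for a constant $A\ge1$. By (5.4) and (5.5),
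$$\mathcal L\big((A+q)z\big)\ge AJ^2+z^2-C_0zJ-C_A(1+z)^{3/2},$$
where $C_0$ does not depend on $A$. Take $A\ge C_0^2$. Then the right side is at least $\frac12z^2-C_A(1+z)^{3/2}$. So $z\le C$ at a maximum point of $(A+q)z$. Since $q$ is bounded, $z\le C$ everywhere. ∎

**Lemma 5.2.** *For each $\eta\in(0,1]$, equation (5.2) has a smooth positive solution with $\min r\le\eta$.*

*Proof.* Use $\rho=r^{-k}$ as the unknown, and require its mean value to be $\eta^{-k}$. This forces $\min r\le\eta$. With $X_s$ replaced by $\mu X_s$, the equation becomes
$$\operatorname{div}\big(k^{-1}r^2\nabla\rho-\mu\rho X_r\big)=0.\tag{5.6}$$
For $\mu=0$ it has a constant solution. We show that the set of $\mu\in[0,1]$ for which a solution exists is closed and open.

*Closedness.* Let $r_*=\min r$. By Lemma 5.1, $r\le Cr_*$ on a ball of radius $r_*$. So $\eta^{-k}\ge c\,r_*^{3-k}$. Since $k>3$, this bounds $r$ away from zero, independently of $\mu$. Lemma 5.1 also bounds $r$ and $\nabla r$ from above. Elliptic regularity for the semilinear equation (5.2) then bounds all derivatives of $r$.

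*Openness.* The linearization of (5.6) in $\rho$ has the form
$$\mathcal A\dot\rho=\operatorname{div}\big(k^{-1}r^2\nabla\dot\rho+\dot\rho\,Y\big)$$
for a smooth vector field $Y$. The formal adjoint $\mathcal A^*$ has no zeroth-order term. By the maximum principle, its kernel consists of the constants, and the constant $1$ is not in its image.

Since $\mathcal A$ has index zero, its image consists of the functions of mean zero, and its kernel is spanned by a function of nonzero mean. So $\mathcal A$ is an isomorphism from $C^{2,1/2}$ functions of mean zero to $C^{0,1/2}$ functions of mean zero. The implicit function theorem and elliptic regularity give openness. ∎

**Proof of Theorem 4.** Take $r$ from Lemma 5.2. The corresponding field $V$ is smooth and preserves a smooth volume form. By (5.1) and Lemma 5.1,
$$\|V\|_{C^1}\le C,\qquad |V-X|\le Cr .$$
It remains to show that $\max r\to0$ as $\eta\to0$.

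By (5.2) and Lemma 5.1, $|B\cdot\nabla r|\le Cr$. Since $|B-kX|\le Cr$, we get $|X(r)|\le Cr$. Hence, along the $X$-orbit of a minimum point of $r$, we have $r\le\eta e^{C|t|}$ at time $t$.

Let $\delta>0$. By minimality and compactness there is $T$ such that every $X$-orbit segment of duration $T$ is $\delta$-dense. Since $|\nabla r|\le C$,
$$\max r\le\eta e^{CT}+C\delta .$$
Let $\eta\to0$ and then $\delta\to0$. ∎

**Proof of Theorem 1.** Suppose that $X$ is a minimal Lipschitz field on $S^3$. It has no zeros. So, for large $n$, the fields $V_n$ of Theorem 4 satisfy the hypotheses of Theorem 3 with a common $L$. Thus there are points $x_n,p_n$ such that the $V_n$-orbit of $x_n$ stays at distance at least $r_0$ from $p_n$.

Pass to a subsequence with $x_n\to x$ and $p_n\to p$. By Gronwall's inequality, the flows of $V_n$ converge to the flow of $X$ uniformly on bounded time intervals. So the $X$-orbit of $x$ stays at distance at least $r_0$ from $p$. This contradicts minimality. ∎

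## 6. Asphericity

We prove Theorem 2. Let $X$ be a minimal Lipschitz field on a closed three-manifold $M$, which is then connected.

The lift of $X$ to a connected finite regular cover is again minimal. Indeed, a minimal set upstairs projects onto $M$, so its finitely many translates fill the cover. These translates are closed, and any two are equal or disjoint. By connectedness there is only one.

We may therefore assume that $M$ is oriented. By Theorem 1 and the Poincaré conjecture, $\pi_1(M)$ is infinite. If $\pi_2(M)=0$, the universal cover is a noncompact 2-connected three-manifold, and hence contractible. So assume that $\pi_2(M)\ne0$. We derive a contradiction.

The only new difficulty is that $\omega$ need not be exact. We replace it by an exact two-form built from orbit segments.

**Step 1: a common ball.** Choose a smooth one-form $\lambda$ with $\lambda(X)>0$. Replace $X$ by $X/\lambda(X)$, and normalize the fields $V_n$ of Theorem 4 in the same way. For large $n$ they are admissible with a common $L$, and they converge uniformly to $X$.

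For each $n$, the Meeks–Yau theorem provides $\tau$-spheres. Since $G\le K\tau^{-2}g$, comparison with a fixed homotopically nontrivial map gives
$$|S|\le K\tau^{-2}.\tag{6.1}$$
Proposition 3.1 gives boxes $Q_n$, each containing a ball of radius $r_0$. After passing to a subsequence, all the $Q_n$ contain one small open geodesic ball $\mathcal B$. Let $\mathcal B'$ be a smaller concentric open ball. Choose $T$ such that every $X$-orbit segment of duration $T$ meets $\mathcal B'$.

Call an $X$-orbit segment a *return segment* if its duration lies in $[1,T+1]$ and both endpoints lie in $\mathcal B'$. Closing it up inside $\mathcal B$ defines a class in $H_1(M;\mathbb R)$. These classes are represented by loops of bounded length, so they form a finite set $\mathcal H$.

**Step 2: zero lies in the convex hull of $\mathcal H$.** This is Schwartzman's cross-section argument [Sc]. Suppose not. Then some smooth closed one-form $\sigma$ is at least $1$ on every class in $\mathcal H$. We may assume that $\sigma$ vanishes on $\mathcal B$.

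Every long orbit segment is a concatenation of return segments and two pieces of bounded duration. So there is $t_0>0$ such that $\sigma$ has positive integral over every orbit segment of duration $t_0$. Let $\phi_X^t$ be the flow of $X$. The Lipschitz function
$$\Phi=\int_0^{t_0}(1-t/t_0)\,\sigma(X)\circ\phi_X^t\,dt$$
satisfies
$$\sigma(X)+X\Phi=\frac1{t_0}\int_0^{t_0}\sigma(X)\circ\phi^t_X\,dt>0 .$$
Mollifying $\Phi$ gives a smooth closed one-form that is positive on $X$. Perturbing its class to a rational one gives a fibration $M\to S^1$ transverse to $X$.

Since $\pi_2(M)\ne0$, the components of a fibre are spheres. By the Lefschetz theorem, some iterate of the return map has a fixed point. So $X$ has a periodic orbit, contrary to minimality.

**Step 3: an exact two-form.** By Step 2 there are return segments, with initial points $x_j$, durations $t_j$ and classes $\mathfrak h_j$, and numbers $c_j>0$, such that $\sum c_j\mathfrak h_j=0$. Fix $n$ so large that the field $V=V_n$ has the following two properties:

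- every $V$-orbit meets $\mathcal B$;
- the $V$-orbit segment of duration $t_j$ from $x_j$ ends in $\mathcal B$ and defines the class $\mathfrak h_j$.

Put $Q=Q_n$. Then $(*)$ holds, and we use the notation of Section 4.

Choose smooth functions $b_j\ge0$ with $\int b_j\Omega=1$. Take their supports in $\mathcal B$, so close to $x_j$ that the second property holds for all initial points in the support. Put
$$\varphi=\sum_jc_j\int_0^{t_j}b_j\circ\phi^{-t}\,dt\ \ge0 .$$
The three-form
$$d(\varphi\omega)=(V\varphi)\,\Omega=\sum_jc_j\,(b_j-b_j\circ\phi^{-t_j})\,\Omega$$
has compact support in $\mathcal B$ and integral zero. So it equals $d\alpha_0$ for a two-form $\alpha_0$ compactly supported in $\mathcal B$. The form $\alpha=\varphi\omega-\alpha_0$ is closed.

Every class in $H^1(M;\mathbb R)$ has a representative $\sigma$ that vanishes on $\mathcal B$. For such $\sigma$,
$$\int_M\sigma\wedge\alpha=\int_M\varphi\,\sigma(V)\,\Omega=\sum_jc_j\langle\sigma,\mathfrak h_j\rangle=0 .$$
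By Poincaré duality, $\alpha=d\beta$ for a smooth one-form $\beta$.

**Step 4: the contradiction.** The one-form $\kappa=\iota_V\alpha=-\iota_V\alpha_0$ annihilates $V$ and has compact support in $Q$. In $Q$ the form $\omega$ is an area form in $y$, independent of $t$. Write $\alpha=dt\wedge\kappa+a(y,t)\,\omega$. Then $d\alpha=0$ says $(\partial_ta)\,\omega=d_y\kappa$. Integrating in $t$ gives
$$\alpha-dI^\pm\kappa=\varphi_\pm(y)\,\omega,\qquad\text{where }\varphi_\pm(y)=\varphi(y,\pm H)\ge0 .$$

The function $\varphi_-$ is not identically zero. Indeed, $\varphi$ is positive along an orbit segment that ends in $Q$ and has duration at least $1>2H$. Such a segment crosses the bottom of $Q$.

Take $\psi$ from Lemma 4.1 for $\beta$, and put
$$\gamma=f^*\beta-d\psi-I\kappa .$$
By Lemma 4.1 and (4.1), $|\gamma|\le K\tau$. Moreover $d\gamma=\hat\varphi\,f^*\omega$, where $\hat\varphi$ equals $\varphi_\pm\circ f$ on $S^\pm$ and $\varphi\circ f$ elsewhere. So by (2.2),
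$$w\,d\gamma=\tau^2\hat\varphi\,w^2\,dA\ge0\quad\text{on all of }S .$$
Keep only the contribution of $f^{-1}(D)\subset S^-$. By (4.4) and (6.1),
$$\Big(\inf_{f^{-1}(D)}|w|\Big)\int_{|y|<R}\varphi_-\,|\omega|\ \le\ \int_Sw\,d\gamma\ \le\ K\tau .$$

The integral on the left is positive and independent of $\tau$. Since $|dh|\le C$, on $f^{-1}(D)$ we have $u\le K|f^*dy|\le K\tau$, by (4.1). So the infimum tends to $1$ as $\tau\to0$. This contradiction proves Theorem 2. ∎

## References

[B] R. Brody, *Compact manifolds and hyperbolicity*, Trans. Amer. Math. Soc. 235 (1978), 213–219.

[CD] T. Colding and C. De Lellis, *The min-max construction of minimal surfaces*, Surveys in Differential Geometry VIII (2003), 75–107.

[CP] D. Cristofaro-Gardiner and R. Prasad, *Low-action holomorphic curves and invariant sets*, arXiv:2401.14445.

[DP] C. De Lellis and F. Pellandini, *Genus bounds for minimal surfaces arising from min-max constructions*, J. Reine Angew. Math. 644 (2010), 47–99.

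[FaH] A. Fathi and M. Herman, *Existence de difféomorphismes minimaux*, Astérisque 49 (1977), 37–59.

[FH] J. Fish and H. Hofer, *Feral curves and minimal sets*, Ann. of Math. 197 (2023), 533–738; arXiv:1812.06554.

[G] W. Gottschalk, *Minimal sets: an introduction to topological dynamics*, Bull. Amer. Math. Soc. 64 (1958), 336–351.

[H] H. Hofer, *Pseudoholomorphic curves in symplectizations with applications to the Weinstein conjecture in dimension three*, Invent. Math. 114 (1993), 515–563.

[HT] M. Hutchings and C. Taubes, *The Weinstein conjecture for stable Hamiltonian structures*, Geom. Topol. 13 (2009), 901–941.

[K] K. Kuperberg, *A smooth counterexample to the Seifert conjecture*, Ann. of Math. 140 (1994), 723–732.

[MT] J. Morgan and G. Tian, *Ricci Flow and the Poincaré Conjecture*, Clay Mathematics Monographs 3, 2007.

[MY] W. Meeks and S.-T. Yau, *Topology of three-dimensional manifolds and the embedding problems in minimal surface theory*, Ann. of Math. 112 (1980), 441–484.

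[P] R. Prasad, *High-dimensional families of holomorphic curves and three-dimensional energy surfaces*, arXiv:2405.01106.

[S] F. Smith, *On the existence of embedded minimal 2-spheres in the 3-sphere, endowed with an arbitrary Riemannian metric*, Ph.D. thesis (supervised by L. Simon), University of Melbourne, 1982.

[Sc] S. Schwartzman, *Asymptotic cycles*, Ann. of Math. 66 (1957), 270–284.

[Sh] W.-X. Shi, *Deforming the metric on complete Riemannian manifolds*, J. Differential Geom. 30 (1989), 223–301.

[Sm] S. Smale, *Mathematical problems for the next century*, in Mathematics: Frontiers and Perspectives, Amer. Math. Soc., 2000, 271–294.

[Su] D. Sullivan, *A homological characterization of foliations consisting of minimal surfaces*, Comment. Math. Helv. 54 (1979), 218–223.

[T1] C. Taubes, *The Seiberg–Witten equations and the Weinstein conjecture*, Geom. Topol. 11 (2007), 2117–2202.

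[T2] C. Taubes, *An observation concerning uniquely ergodic vector fields on 3-manifolds*, J. Gökova Geom. Topol. 3 (2009), 9–21.
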